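\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\cut}{\mathrm{cut}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[An exponential bound for sums and products]{An exponential bound for monochromatic sums and products in finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $r$-colouring of the non-zero elements of a finite field of order at least $\exp(r^{O(1)})$ contains a monochromatic quadruple $x,y,x+y,xy$. Up to the value of the exponent, this determines the bound in a theorem of Green and Sanders. For each fixed $k$, a bound of the same shape guarantees $k$ elements which share their colour with all of their pairwise sums and products.

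The obstructions to uniformity in this problem are quadratic phases twisted by multiplicative characters. Following an idea of Prendiville, we run an increment argument relative to their level sets. These sets are Fourier uniform enough that no increment need depend on their density.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many colouring theorems are proved by passing to smaller and smaller structured neighbourhoods of the origin. The resulting bound depends on whether each step pays for the density of the neighbourhood reached in the previous one. If it does, one typically ends up with a tower whose height grows with the number of colours. Prendiville \cite{Pre} showed how to avoid this payment when the neighbourhoods are high-rank quadratic level sets in $\F_p^n$: such sets are so Fourier uniform that functions on them can be analysed as though they were dense. This gave an exponential bound on the Ramsey number of Brauer quadruples in $\F_3^n$. Here we apply the same principle to a non-linear configuration.

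Hindman (see \cite{Hin}) asked whether every finite colouring of the positive integers contains a monochromatic quadruple
\begin{equation}\label{eq:quad}
x,\quad y,\quad x+y,\quad xy.
\end{equation}
Green and Sanders \cite{GS} proved the analogue in prime fields: any $r$-colouring of $\F_p$ has at least $c_rp^2$ such quadruples, for some $c_r>0$. We show that the dependence on $r$ is a single exponential, and that this holds in every finite field.

\begin{theorem}[Exponential upper bound for sums and products]\label{thm:two}
There is an absolute constant $C$ with the following property. If $r\geq 2$ and $q\geq \exp(r^C)$ is a prime power, then every $r$-colouring of $\F_q^\times$ contains at least $\exp(-r^C)q^2$ monochromatic quadruples \eqref{eq:quad}.
\end{theorem}

The proof in \cite{GS} is an induction on the number of colours with a regularity lemma at each stage, and as far as we can see it gives nothing better than tower-type bounds. Before that, Shkredov \cite{Shk} had treated the triple $x,x+y,xy$ in $\F_p$, for which a density theorem holds. No density theorem holds for \eqref{eq:quad}.

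The qualitative theory has since advanced a great deal. Moreira \cite{Mor} found the triple $x,x+y,xy$ in the integers, and Bowen and Sabok \cite{BS} found \eqref{eq:quad} in the rationals. Alweiss \cite{Alw} obtained all subset sums and products of $k$ rationals, and a recent preprint \cite{OAI} does the same in the integers. By compactness, these results apply to all fields of sufficiently large characteristic. On the quantitative side, Green and Sawhney \cite{GSaw} proved a double exponential bound for the pair $x+y,xy$ in the integers. We know of no earlier exponential bound for \eqref{eq:quad} in any family of fields.

Both exponentials in Theorem \ref{thm:two} are necessary, as a standard colouring shows.

\begin{proposition}[Exponential lower bound for sums and products]\label{prop:lower}
If $q\leq 2^{r/2}$, then some $r$-colouring of $\F_q^\times$ has no monochromatic quadruple \eqref{eq:quad}. For every prime $p$, some $r$-colouring of $\F_p^\times$ has at most $2^{2-r}p^2$ of them.
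\end{proposition}

\begin{proof}
The sets $\pm(p/2^{i+1},p/2^i]$ with $1\leq i\leq \log_2p$ are sum-free modulo $p$ and cover $\F_p^\times$. Colour an element of $\F_p^n\setminus\{0\}$ by the position of its first non-zero coordinate and by a set of this list containing that coordinate. This uses at most $2\log_2 (p^n)$ colours, and each class is sum-free. For the second claim, use the sets with $i\leq s:=\lfloor (r-1)/2\rfloor$, and give the last colour to the remaining elements, of which there are at most $p/2^s$.
\end{proof}

Theorem \ref{thm:two} is the case $k=2$ of our main result.

\begin{theorem}[Exponential upper bound for pairwise sums and products]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $k,r\geq 2$, put $Q:=\exp\big((kr)^{Ck^2}\big)$ and let $q\geq Q$ be a prime power. Then in any $r$-colouring of $\F_q^\times$ there are at least $q^k/Q$ tuples $(x_1,\dots,x_k)$ for which the $k^2$ elements
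\begin{equation}\label{eq:clique}
x_i\quad(1\leq i\leq k),\qquad x_i+x_j,\quad x_ix_j\quad (1\leq i<j\leq k)
\end{equation}
are distinct, non-zero and of the same colour.
\end{theorem}

So for fixed $k$ and large $q$, the least number of colours needed to avoid \eqref{eq:clique} in $\F_q^\times$ lies between $(\log q)^{\Omega_k(1)}$ and $2\log_2q$. We do not determine the correct exponent, and our method does not treat sums or products of three or more of the $x_i$.

Quadratic level sets arise because of the identity $x^2+y^2=(x+y)^2-2xy$. Green and Sanders showed that the obstructions to counting \eqref{eq:quad} are products of quadratic phases and multiplicative characters. We build a nested sequence of smoothed level sets of such functions, which we call \emph{levels}. We then place $x$ and $x+y$ on one level, $xy$ on a deeper level, and $y$ on a deeper level still. There are two difficulties which have no counterpart for Brauer quadruples.

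First, the regularity established on the level of $xy$ has to survive the later refinements needed for $y$. To arrange this, we regularise a fixed $L^2$ model of each colour class, which records all of its correlations down to a negative power of $q$. Second, once $y$ is deep, $x$ and $xy$ have nearly the same multiplicative phases, so the colour must be dense at the same phases on two different levels. We therefore group the levels into blocks, within which the multiplicative constraint is frozen, and use positive definiteness to make the levels of a block correlate.

\subsection{Paper organisation}
In \S\ref{sec:spec} we embed $\F_q^\times$ as a Fourier uniform subset of a larger group and construct the models. In \S\ref{sec:control} we show that models suffice for counting sums and products. The increment argument is in \S\ref{sec:increment}, and we use it to build the levels in \S\ref{sec:levels}. The estimates relative to these levels are proved in \S\ref{sec:relative}, and Theorem \ref{thm:main} is deduced in \S\ref{sec:proof}.

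\subsection{Acknowledgement of earlier ideas}
The plan of iterating relative to Fourier uniform quadratic level sets comes from \cite{Pre}, and Lemma \ref{lem:model} is a variant of the spectral estimate in \cite[\S2]{Pre}. Lemma \ref{lem:control} is a version, valid in every characteristic, of a generalised von Neumann estimate of Green and Sanders \cite{GS}. Localisation to Bohr sets is due to Bourgain \cite{Bou}, and smoothed Bohr cutoffs appear in work of Green \cite{Gre}. Increments run for all colours at once are used in \cite{CP,CS}. Lemma \ref{lem:count} is the usual Cauchy--Schwarz argument with a pseudorandom majorant, as in \cite{GT,CFZ}. The only deep result that we assume is Weil's bound.

\subsection{Notation}
Write $\F:=\F_q$ and $V:=\F^\times$. The symbol $\E$ denotes a uniform average. For a function $F$ on a finite abelian group $Z$, written multiplicatively, set
\[
\hat F(\xi):=\E_uF(u)\overline{\xi(u)},\qquad \norm{F}_2^2:=\E_u|F(u)|^2,\qquad \norm{F}_A:=\sum_{\xi\in\hat Z}|\hat F(\xi)|.
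\]
The norm $\norm{\cdot}_A$ is submultiplicative and dominates $\norm{\cdot}_\infty$. Convolution is defined by $F*F'(u):=\E_{u'}F(u/u')F'(u')$.

A \emph{kernel} is a real function $R$ on a product of two finite sets, each carrying a measure. Its \emph{cut norm} $\norm{R}_{\cut}$ is the supremum of $|\int R(x,y)f_1(x)f_2(y)|$ over 1-bounded $f_1,f_2$. Its \emph{box norm} is given by
\[
\norm{R}_\square^4:=\int R(x,y)R(x,y')R(x',y)R(x',y').
\]
This is the sum of the fourth powers of the singular values of the associated integral operator. Hence the box norm does not increase on restriction to subsets, and
\begin{equation}\label{eq:box}
\norm{R}_\square^2\leq \norm{R}_{\mathrm{op}}\norm{R}_{L^2}.
\end{equation}
If the four copies of $R$ above are replaced by four different kernels, the integral is at most the product of their box norms (the Gowers--Cauchy--Schwarz inequality).

Implicit constants in $O(\cdot)$, $\Omega(\cdot)$ and $\ll$ are absolute unless a subscript indicates otherwise.

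\section{A spectral estimate on a Fourier uniform curve}\label{sec:spec}

We begin with a description of quadratic phases which is valid in all characteristics. Let $U$ be the multiplicative group of elements $1+a_1T+a_2T^2$ of the ring $\F[T]/(T^3)$. Define $\kappa:\F\to U$ and $\sigma:U\to U$ by
\[
\kappa(x):=1+xT,\qquad \sigma(1+a_1T+a_2T^2):=1+a_1T^2.
\]
Then $\sigma$ is a homomorphism, $\sigma\circ\sigma$ is trivial, and $\sigma\circ\kappa$ embeds the additive group of $\F$ in $U$. Sums and products are linked by the identity
\begin{equation}\label{eq:identity}
\kappa(x)\kappa(y)=\kappa(x+y)\,\sigma(\kappa(xy)).
\end{equation}
Fix a non-trivial additive character $\psi$ of $\F$. The functions $\xi\circ\kappa$ with $\xi\in\hat U$ include all additive characters. When $q$ is odd, they are exactly the phases $\psi(ax^2+bx)$.

Put $\Gamma:=U\times V$, and define the curve $\gamma:V\to\Gamma$ by $\gamma(x):=(\kappa(x),x)$. Functions on $U$ or $V$ are also regarded as functions on $\Gamma$.

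\begin{lemma}[Fourier uniformity of the curve]\label{lem:weil}
Every non-trivial $\theta\in\hat\Gamma$ satisfies $|\E_{x\in V}\theta(\gamma(x))|\leq 4q^{-1/2}$. Consequently, for any $F:\Gamma^s\to\C$,
\[
\big|\E_{x_1,\dots,x_s\in V}F(\gamma(x_1),\dots,\gamma(x_s))-\E_{\Gamma^s}F\big|\leq 4q^{-1/2}\norm{F}_A.
\]
\end{lemma}

\begin{proof}
Write $\theta=(\xi,\chi)$ and set $\chi(0):=0$. To a monic polynomial $f=X^n+a_1X^{n-1}+a_2X^{n-2}+\dotsb$ assign the value $\xi(1+a_1T+a_2T^2)\chi(f(0))$. This is a non-principal character in the sense of Hayes \cite{Hay}. Its sum over monic polynomials of any degree $n\geq 3$ vanishes, so its $L$-function is a polynomial of degree at most two. By Weil's Riemann hypothesis for curves, the inverse roots of this polynomial have modulus at most $\sqrt q$ (see \cite{Weil,Rhin}). The linear coefficient is $\sum_{x\in V}\theta(\gamma(x))$, which therefore has modulus at most $2\sqrt q$. The second claim follows by Fourier expansion.
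\end{proof}

\begin{definition}[Model]
For $\phi:V\to\R$ and $\theta\in\hat\Gamma$, write $\tilde\phi(\theta):=\E_{x\in V}\phi(x)\overline{\theta(\gamma(x))}$. A function $F:\Gamma\to\R$ is a \emph{$\delta$-model} of $\phi$ if $|\hat F(\theta)-\tilde\phi(\theta)|\leq\delta$ for all $\theta$.
\end{definition}

If $F$ is a $\delta$-model of $\phi$ and $\Psi:\Gamma\to\R$, then $F\Psi$ is a $\delta\norm{\Psi}_A$-model of $\phi\cdot(\Psi\circ\gamma)$. By Lemma \ref{lem:weil}, $\Psi$ is a $4q^{-1/2}\norm{\Psi}_A$-model of $\Psi\circ\gamma$.

The curve has density $q^{-2}$ in $\Gamma$, but this density plays no part in the next bound.

\begin{lemma}[Spectral estimate]\label{lem:model}
Let $\phi:V\to\R$ satisfy $\norm{\phi}_2^2\leq2$, and let $\delta\geq4q^{-1/4}$. Then $\phi$ has a $\delta$-model $F$ with $\norm{F}_2\leq 2$ and $\norm{F}_A\leq 4/\delta$.
\end{lemma}

\begin{proof}
Let $F$ be the sum of $\tilde\phi(\theta)\theta$ over those $\theta$ with $|\tilde\phi(\theta)|\geq\delta$. This is real and is a $\delta$-model of $\phi$. Put $\Sigma:=\norm{F}_2^2$, so that $\norm{F}_A\leq\Sigma/\delta$. Since $\Sigma=\E_x\phi(x)F(\gamma(x))$, the Cauchy--Schwarz inequality and Lemma \ref{lem:weil} give
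\[
\Sigma^2\leq 2\,\E_xF(\gamma(x))^2\leq 2\Sigma+8q^{-1/2}\delta^{-2}\Sigma^2\leq 2\Sigma+\tfrac12\Sigma^2.
\]
Hence $\Sigma\leq 4$.
\end{proof}

\section{Quadratic control of sums and products}\label{sec:control}

The aim of this section is to approximate the kernel $g(x+y)h(xy)$ by a function of $\gamma(x)\gamma(y)$. For functions on the additive group $\F$ we write $\Delta_dg(z):=g(z)\overline{g(z+d)}$ and $\hat g(\beta):=\E_zg(z)\psi(-\beta z)$, and we set
\[
\norm{g}_u:=\max_{\xi\in\hat U}\big|\E_{z\in\F}\,g(z)\xi(\kappa(z))\big|.
\]

\begin{lemma}[Control by quadratic phases]\label{lem:control}
If $f_1,f_2,h:V\to\C$ are 1-bounded and $g:\F\to\C$ is bounded by $B$, then
\[
\big|\E_{x,y\in V}f_1(x)f_2(y)g(x+y)h(xy)\big|^8\ll\norm{g}_2^6\norm{g}_u^2+B^8/q.
\]
\end{lemma}

\begin{proof}
Call the average $\Lambda$, and set $f_1(0)=f_2(0)=0$. Applying Cauchy--Schwarz in the variable $xy$ gives $|\Lambda|^2\leq4\,\E_{c\in V}|\Lambda_c|$, where
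\[
\Lambda_c:=\E_{x,y\in\F}f_1(x)\overline{f_1(cx)}f_2(y)\overline{f_2(y/c)}\,g(x+y)\overline{g(cx+y/c)}.
\]
Put $w(d,\beta):=|\widehat{\Delta_dg}(\beta)|^2$. If $c^2\neq1$, then $(x+y,cx+y/c)$ is uniformly distributed on $\F^2$. Two more applications of Cauchy--Schwarz then give
\[
|\Lambda_c|^4\leq\E_{d,d'\in\F}\big(\E_z\Delta_{d'}\Delta_dg(z)\big)\overline{\big(\E_z\Delta_{d'/c}\Delta_{cd}g(z)\big)}=\E_{d\in\F}\sum_\beta w(d,\beta)w(cd,c\beta).
\]
The right-hand side is non-negative for every $c$. The terms with $d=0$ contribute $O(B^8/q)$ to $\E_c|\Lambda_c|^4$, as does the trivial bound for those $c$ with $c^2=1$. For $d\neq0$ we write $\beta=ad$ and average over $c$. Since $\E_d\sum_\beta w(d,\beta)=\norm{g}_2^4$, we obtain
\[
|\Lambda|^8\ll\norm{g}_2^4\max_{a\in\F}\E_{d\in\F}\,w(d,ad)+B^8/q.
\]

Given $a$, choose $\xi\in\hat U$ with $\xi(\sigma(\kappa(s)))=\psi(-as)$ for all $s$, and put $g_a:=g\cdot(\xi\circ\kappa)$. By \eqref{eq:identity} we have $w(d,ad)=|\E_z\Delta_dg_a(z)|^2$. Therefore
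\[
\E_d\,w(d,ad)=\sum_\beta|\hat g_a(\beta)|^4\leq\norm{g}_2^2\norm{g}_u^2.\qedhere
\]
\end{proof}

From now on we fix $\eta:=q^{-1/30}$. Functions on $V$ are extended by zero to $\F$.

\begin{lemma}[Transferring the kernel]\label{lem:transfer}
Let $B\geq1$, and let $g,h:V\to\R$ be bounded by $B$. Let $\mathcal G$ be a $B\eta$-model of $g$ with $\norm{\mathcal G}_2\leq B$ and $\norm{\mathcal G}_A\leq B/\eta$, and let $\mathcal H$ be a $B\eta^2$-model of $h$. Define
\begin{equation}\label{eq:Phi}
G(u):=\E_{v\in V}\mathcal G(u,v),\qquad \Phi(u,v):=\E_{u'\in U}\,G\big(u/\sigma(u')\big)\mathcal H(u',v).
\end{equation}
Then $\norm{\Phi}_A\leq\norm{\mathcal G}_A\norm{\mathcal H}_A$. With respect to the uniform probability measure on $V\times V$, the kernel
\[
g(x+y)h(xy)-\Phi(\gamma(x)\gamma(y))
\]
has cut norm $O(B^2\eta^{1/4})$.
\end{lemma}

\begin{proof}
The first claim follows from $\hat\Phi(\xi,\chi)=\hat{\mathcal G}(\xi,1)\hat{\mathcal H}(\xi\circ\sigma,\chi)$.

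Let $f_1,f_2$ be 1-bounded, and put $g':=g-G\circ\kappa$ on $\F$. Then $|g'|\leq 2B/\eta$. Lemma \ref{lem:weil} and the definition of a model give $\norm{g'}_2\ll B$ and $\norm{g'}_u\ll B\eta$. By Lemma \ref{lem:control}, we may replace $g$ by $G\circ\kappa$ in the average $\E_{x,y} f_1(x)f_2(y)g(x+y)h(xy)$ at a cost of $O(B^2\eta^{1/4})$. By \eqref{eq:identity}, the new average equals
\[
\sum_{\xi\in\hat U}\hat G(\xi)\,\E_{x,y\in V}f_1(x)\xi(\kappa(x))f_2(y)\xi(\kappa(y))h_\xi(xy),
\]
where $h_\xi(s):=h(s)\overline{\xi(\sigma(\kappa(s)))}$.

The Fourier coefficient of $h_\xi$ at $\chi\in\hat V$ is $\tilde h(\xi\circ\sigma,\chi)$. That of $H_\xi(v):=\E_{u'}\mathcal H(u',v)\overline{\xi(\sigma(u'))}$ is $\hat{\mathcal H}(\xi\circ\sigma,\chi)$. By Parseval's identity on $V$, replacing each $h_\xi$ by $H_\xi$ costs at most $\norm{G}_A B\eta^2\leq B^2\eta$ in total. Finally, $\sum_\xi\hat G(\xi)\xi(u)H_\xi(v)=\Phi(u,v)$.
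\end{proof}

\section{Energy increment relative to Bohr weights}\label{sec:increment}

In this section $Z$ is any finite abelian group. We use exponential weights in place of Bohr sets, since they are positive definite and approximately invariant in a pointwise sense.

\begin{definition}[Bohr weight]
Let $S\subset\hat Z$ contain the trivial character, and let $t\geq1$. The \emph{Bohr weight} with \emph{frequencies} $S$ and \emph{dilation} $t$ is
\[
\mu:=\frac{e^{-N}}{\E\, e^{-N}},\qquad\text{where}\quad N(u):=t\sum_{\xi\in S}|1-\xi(u)|.
\]
We call $N$ its \emph{gauge} and $\log\mu(1)$ its \emph{cost}.
\end{definition}

\begin{lemma}[Properties of Bohr weights]\label{lem:bohr}
With the notation above:
\begin{enumerate}[(i)]
\item the cost of $\mu$ is at most $1+|S|\log(8t|S|)$;
\item $\mu$ is symmetric, $0\leq\hat\mu\leq1$, $\norm{\mu}_A=\mu(1)$ and $\norm{\sqrt\mu}_A=\sqrt{\mu(1)}$;
\item $e^{-N(u')}\mu(u)\leq\mu(uu')\leq e^{N(u')}\mu(u)$;
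\item if $\mu$ has cost at most $L$, and $0\leq N'\leq N/\lambda$ with $\lambda\geq1$, then $\E\,\mu e^{N'}\leq e^{L/\lambda}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut the circle into at most $8t|S|$ arcs of length at most $1/(t|S|)$. By the pigeonhole principle, $N\leq1$ on a set of density at least $(8t|S|)^{-|S|}$. This gives (i).

For $s>0$, the function $e^{-s|z|}$ is positive definite on $\R^2$, its Fourier transform being a Poisson kernel. As $|1-\xi(u/u')|=|\xi(u)-\xi(u')|$, it follows that $e^{-sN}$ is a product of positive definite functions on $Z$. This gives (ii).

Part (iii) holds because $N$ is symmetric and subadditive. Part (iv) follows from $\E\,\mu e^N=\mu(1)$ and Jensen's inequality.
\end{proof}

\begin{definition}[Regular weight]\label{def:regular}
Let $\pi$ be a finite-dimensional unitary representation of $Z$, and write $\pi(\mu):=\E_u\mu(u)\pi(u)$. We say that $\mu$ is \emph{$\eps$-regular} for a vector $F$ under $\pi$ if, for every vector $F'$,
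\[
\E_u\,\mu(u)\big|\ang{\pi(u)F-\pi(\mu)F,F'}\big|^2\leq\eps^2\norm{F}^2\norm{F'}^2.
\]
\end{definition}

The number of steps in the following lemma is independent of the weight from which we start.

\begin{lemma}[Relative energy increment]\label{lem:increment}
Let $F_1,\dots,F_n$ be vectors in finite-dimensional unitary representations $\pi_1,\dots,\pi_n$ of $Z$. Let $0<\eps\leq1\leq L$ and $\lambda\geq80nL\eps^{-6}$, and put $d:=5n\eps^{-4}$. Fix $S$ and $t$, and suppose that all Bohr weights with at most $|S|+d$ frequencies and dilation at most $\lambda^dt$ have cost at most $L$. Then there is a Bohr weight which is $\eps$-regular for every $F_i$, whose frequencies consist of $S$ and at most $d$ further characters, and whose dilation lies between $t$ and $\lambda^dt$.
\end{lemma}

\begin{proof}
We may assume that each $\norm{F_i}=1$. Let $s_i(\xi)$ be the squared norm of the component of $F_i$ in the $\xi$-eigenspace of $\pi_i$, so that $\sum_\xi s_i(\xi)=1$. Define the energy
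\[
\mathcal E(\mu):=\sum_{i}\sum_{\xi}s_i(\xi)\hat\mu(\xi)\in[0,n].
\]
It suffices to show that if $\mu$ is not regular for some $F_i$, then adding one frequency and multiplying the dilation by $\lambda$ increases the energy by at least $\eps^4/4$.

Let $c(\xi,\xi'):=\hat\mu(\xi\overline{\xi'})-\hat\mu(\xi)\hat\mu(\xi')$ be the covariance of $\xi$ and $\xi'$ under $\mu$. Expanding Definition \ref{def:regular} into eigenspaces and applying Cauchy--Schwarz, irregularity implies that $\sum_{\xi,\xi'} s_i(\xi)s_i(\xi')c(\xi,\xi')^2>\eps^4$. Choose $\xi'$ with $\sum_\xi s_i(\xi)c(\xi,\xi')^2>\eps^4$, and let $\Xi$ be the set of $\xi$ with $|c(\xi,\xi')|\geq\eps^2/2$. Since $c(\xi,\xi')^2\leq1-\hat\mu(\xi)^2\leq2(1-\hat\mu(\xi))$, we have
\begin{equation}\label{eq:gain}
\sum_{\xi\in\Xi}s_i(\xi)(1-\hat\mu(\xi))\geq\tfrac38\eps^4.
\end{equation}

Let $\mu'$ be obtained from $\mu$ by adding the frequency $\xi'$ and multiplying the dilation by $\lambda$. Put $\delta:=2L/\lambda\leq\eps^6/(40n)$. If $N$ is the gauge of $\mu$, then Lemma \ref{lem:bohr}(iii) gives
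\[
\hat\mu(\xi)|1-\xi(u')|\leq\E_u|\mu(uu')-\mu(u)|\leq e^{N(u')}-1
\]
for every $\xi$. So by Lemma \ref{lem:bohr}(iv),
\begin{equation}\label{eq:invariance}
\hat\mu(\xi)\,\E\,\mu'|1-\xi|\leq\delta\quad\text{for all }\xi,\qquad\text{and}\qquad\E\,\mu'|1-\xi'|\leq\delta.
\end{equation}
In particular, $\hat\mu'(\xi)\geq\hat\mu(\xi)\hat\mu'(\xi)\geq\hat\mu(\xi)-\delta$ for all $\xi$.

If $\xi\in\Xi$, then one of $\hat\mu(\xi)$ and $\hat\mu(\xi\overline{\xi'})$ is at least $\eps^2/2$. In either case \eqref{eq:invariance} yields $\hat\mu'(\xi)\geq1-3\delta\eps^{-2}$. Combining this with \eqref{eq:gain},
\[
\mathcal E(\mu')-\mathcal E(\mu)\geq\tfrac38\eps^4-3\delta\eps^{-2}-n\delta\geq\tfrac14\eps^4.\qedhere
\]
\end{proof}

\section{A nested sequence of quadratic level sets}\label{sec:levels}

Fix $k,r\geq 2$ and an $r$-colouring of $V$. With $C_0$ a large absolute integer, set
\[
m:=C_0kr,\qquad\eps:=m^{-6k^2},\qquad L:=\eps^{-15},\qquad K:=e^L.
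\]
We assume that $q\geq K^{C_1k^2}$, where the absolute constant $C_1$ is chosen last. We call a quantity \emph{negligible} if it is $O(K^{O(1)}q^{-\Omega(1)})$.

The \emph{levels} are the integers $1\leq\ell\leq krm$. We divide them into $kr$ \emph{blocks}, each consisting of $m$ consecutive levels. To each level we shall attach a Bohr weight $\mu_\ell$ on $U$ with gauge $N_\ell$, and a Bohr weight $\nu_\ell$ on $V$ with gauge $M_\ell$. All of these will have cost at most $L$.

Once $\mu_\ell$ and $\nu_\ell$ have been chosen, we put $\omega_\ell:=\sqrt{\mu_\ell\nu_\ell}$, a function on $\Gamma$. For each colour class $A$ we define the following functions on $V$, suppressing $A$ from the notation:
\[
\phi_\ell:=1_A\cdot(\omega_\ell\circ\gamma),\qquad g_\ell:=\phi_\ell\sqrt{\nu_\ell},\qquad h_\ell:=\phi_\ell\sqrt{\mu_\ell\circ\kappa}.
\]
Lemma \ref{lem:weil} gives $\norm{\phi_\ell}_2^2\leq2$. So by Lemma \ref{lem:model} we can fix an $\eta$-model $F_\ell$ and an $\eta^2$-model $F'_\ell$ of $\phi_\ell$, with
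\[
\norm{F_\ell}_2,\ \norm{F'_\ell}_2\leq2,\qquad \norm{F_\ell}_A\leq 4\eta^{-1},\qquad \norm{F'_\ell}_A\leq4\eta^{-2}.
\]
Then $F_\ell\sqrt{\nu_\ell}$ is a $K\eta$-model of $g_\ell$, and $F'_\ell\sqrt{\mu_\ell}$ is a $K\eta^2$-model of $h_\ell$. Their marginals
\[
G_\ell(u):=\E_vF_\ell(u,v)\sqrt{\nu_\ell(v)},\qquad H_\ell(v):=\E_uF'_\ell(u,v)\sqrt{\mu_\ell(u)}
\]
satisfy $\norm{G_\ell}_2,\norm{H_\ell}_2\leq2$, by Cauchy--Schwarz.

The groups $U$ and $V$ act on $L^2(U)$ and $L^2(V)$ by translation. There is also a \emph{twisted} action of $U$ on $L^2(U)$, in which $u'$ sends $G(u)$ to $G(u/\sigma(u'))$.

\begin{proposition}[Existence of regular levels]\label{prop:levels}
The weights can be chosen, each with cost at most $L$, so that $\nu_\ell$ is constant on each block and the following hold for every colour class.
\begin{enumerate}[(i)]
\item If $\ell<\ell'$, then $N_\ell$ and $N_\ell\circ\sigma$ are at most $\eps N_{\ell'}/L$. Moreover, $\mu_{\ell'}$ is $\eps$-regular for $G_\ell$, both under translation and under the twisted action.
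\item If $\ell$ lies in an earlier block than $\ell'$, then $M_\ell\leq\eps M_{\ell'}/L$, and $\nu_{\ell'}$ is $\eps$-regular for $H_\ell$ under translation.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\lambda:=\eps^{-22}$ and $D:=\eps^{-5}$. By Lemma \ref{lem:bohr}(i), a Bohr weight with at most $3D$ frequencies and dilation at most $\lambda^D$ has cost $O(D^2\log D)$. This is at most $L=D^3$ when $C_0$ is large.

On each group we start with the trivial frequency and dilation $1$, and we treat the levels in order. At the start of a new block, we multiply the dilation on $V$ by $\lambda$ and apply Lemma \ref{lem:increment} to all the functions $H_\ell$ defined so far. This gives the weight on $V$ for the whole block. At each new level, we replace the data $(S,t)$ on $U$ by $(S\cup S\circ\sigma,\lambda t)$, and apply Lemma \ref{lem:increment} to all the functions $G_\ell$ defined so far, under both actions.

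There are at most $m^2$ applications on each group. Each involves at most $m^3$ vectors, and $\lambda\geq80m^3L\eps^{-6}$. So on each group we multiply the dilation by $\lambda$ at most $m^2(1+5m^3\eps^{-4})\leq D$ times, and Lemma \ref{lem:increment} adds at most $D$ frequencies in all. Since $\sigma\circ\sigma$ is trivial, every frequency on $U$ is trivial or has the form $\xi$ or $\xi\circ\sigma$ with $\xi$ one of those added. Thus there are never more than $3D$ frequencies, and the hypothesis on costs holds throughout.

Finally, in (i) and (ii) we have $N_\ell\leq N_{\ell'}/\lambda$, $N_\ell\circ\sigma\leq3DN_{\ell'}/\lambda$ and $M_\ell\leq M_{\ell'}/\lambda$, while $3D/\lambda\leq\eps/L$.
\end{proof}

The level set attached to $\ell$ is
\[
X_\ell:=\{x\in V:N_\ell(\kappa(x))+M_\ell(x)\leq4L\}.
\]
We equip it with the measure $P_\ell$ which has density $\omega_\ell(\gamma(x))^2$ with respect to the uniform probability measure on $V$. For $x\in X_\ell$, each of $\mu_\ell(\kappa(x))$, $\nu_\ell(x)$ and their product is at least $K^{-4}$. For $x\notin X_\ell$, the product is at most $K^{-2}$. Hence Lemma \ref{lem:weil} gives
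\begin{equation}\label{eq:mass}
1-1/m\leq P_\ell(X_\ell)\leq2.
\end{equation}

\section{Uniformity and expansion relative to the level sets}\label{sec:relative}

Throughout this section we fix a colour class $A$. Call a triple of levels $(\ell,\ell',\ell'')$ \emph{admissible} if $\ell<\ell'$ lie in the same block and $\ell''$ lies in a later block. For such a triple, define a kernel on $(X_\ell,P_\ell)\times(X_{\ell''},P_{\ell''})$ by
\[
W_{\ell,\ell',\ell''}(x,y):=\frac{g_\ell(x+y)h_{\ell'}(xy)}{\omega_\ell(\gamma(x))}.
\]
It takes values in $[0,K^5]$, and it vanishes unless $x+y$ and $xy$ both lie in $A$. We shall show that it is close to a function of $x$ alone, and that this function is rarely small on $A$.

Let $\rho(u):=\E_{u'}\mu_{\ell'}(u')\mu_{\ell''}(u/\sigma(u'))$. This is a symmetric probability density on $U$, with $0\leq\hat\rho\leq1$ and $\norm{\rho}_A\leq K$. Define the local averages
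\[
g^*(u):=\E_{z\in V}\,g_\ell(z)\rho(u/\kappa(z)),\qquad h^*:=h_{\ell'}*\nu_{\ell''},
\]
and their normalised versions
\[
a_{\ell,\ell',\ell''}(x):=\frac{g^*(\kappa(x))}{\sqrt{\mu_\ell(\kappa(x))}},\qquad b_{\ell',\ell''}(x):=\frac{h^*(x)}{\sqrt{\nu_{\ell'}(x)}}.
\]
We drop the subscripts when the triple is clear, and recall that $\nu_\ell=\nu_{\ell'}$.

Proposition \ref{prop:levels} and Lemma \ref{lem:bohr}(iv) give $\E\,\rho e^{N_\ell}\leq e^{2\eps}$ and $\E\,\nu_{\ell''}e^{M_\ell}\leq e^{\eps}$. So Lemma \ref{lem:bohr}(iii) and Jensen's inequality yield the pointwise estimates
\begin{equation}\label{eq:smooth}
\tfrac12\sqrt{\mu_\ell}\leq\sqrt{\mu_\ell}*\rho\leq2\sqrt{\mu_\ell},\qquad\tfrac12\sqrt{\nu_\ell}\leq\sqrt{\nu_\ell}*\nu_{\ell''}\leq2\sqrt{\nu_\ell}.
\end{equation}
Bounding $1_A$ by $1$ and using Lemma \ref{lem:weil}, we have $g^*\leq\sqrt{\mu_\ell}*\rho$ and $h^*\leq\sqrt{\nu_\ell}*\nu_{\ell''}$ up to negligible errors. Therefore
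\begin{equation}\label{eq:ab}
0\leq a\leq3\quad\text{and}\quad0\leq b\leq3\qquad\text{on }X_\ell.
\end{equation}
The definition of $b_{\ell',\ell''}$ and this bound on it are valid for every $\ell'$ in the block of $\ell$.

\begin{proposition}[Relative uniformity]\label{prop:uniform}
For every admissible triple:
\begin{enumerate}[(i)]
\item the kernel $W(x,y)-a(x)b(x)$ has box norm $O(\eps^{1/2})$;
\item there is a kernel $W^+$ such that $W+9\leq W^+\leq K^{O(1)}$ and $\norm{W^+-11}_{\cut}$ is negligible.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\Phi$ be given by \eqref{eq:Phi} for the models $F_\ell\sqrt{\nu_\ell}$ and $F'_{\ell'}\sqrt{\mu_{\ell'}}$. Abbreviating $G:=G_\ell$ and $H:=H_{\ell'}$, we have
\[
\Phi(u,v)=\E_{u'}G(u/\sigma(u'))F'_{\ell'}(u',v)\sqrt{\mu_{\ell'}(u')}.
\]
Put $G'(u):=\E_{u'}\mu_{\ell'}(u')G(u/\sigma(u'))$, $G'':=G'*\mu_{\ell''}=G*\rho$ and $H'':=H*\nu_{\ell''}$.

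We first work on $\Gamma$. Fix $v$, and take the inner product of $\Phi(\cdot,v)-H(v)G'$ with a unit vector $F'\in L^2(U)$. With $\pi$ the twisted action, this inner product is
\[
\E_{u'}F'_{\ell'}(u',v)\sqrt{\mu_{\ell'}(u')}\,\ang{\pi(u')G-\pi(\mu_{\ell'})G,F'}.
\]
By Cauchy--Schwarz and the regularity of $\mu_{\ell'}$, it has modulus at most $2\eps\norm{F'_{\ell'}(\cdot,v)}_2$. Squaring and averaging over $v$, we obtain
\begin{equation}\label{eq:split}
\norm{\Phi-G'H}_{L^2(\Gamma)}\leq4\eps.
\end{equation}

Now consider the kernel on $\Gamma\times\Gamma$ given by
\[
R\big((u_1,v_1),(u_2,v_2)\big):=\Phi(u_1u_2,v_1v_2)-G''(u_1)H''(v_1).
\]
We give the first copy of $\Gamma$ the uniform probability measure, and the second the density $\mu_{\ell''}\nu_{\ell''}$. By \eqref{eq:split}, $\norm{R}_{L^2}\ll1$, and $R$ is within $4\eps$ in $L^2$ of
\[
\big[G'(u_1u_2)-G''(u_1)\big]H(v_1v_2)+G''(u_1)\big[H(v_1v_2)-H''(v_1)\big].
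\]
Each summand is the tensor product of a kernel on $U\times U$ and a kernel on $V\times V$. The unbracketed kernels have $L^2$ norm at most $2$. The bracketed kernels have operator norm at most $2\eps$, by the regularity of $\mu_{\ell''}$ for $G$ and of $\nu_{\ell''}$ for $H$. (For the first, note that $G'=\pi(\mu_{\ell'})G$, and that $\pi(\mu_{\ell'})$ is a contraction commuting with translations.) Hence $\norm{R}_{\mathrm{op}}\ll\eps$, and \eqref{eq:box} gives $\norm{R}_\square^4\ll\eps^2$.

Next we return to the curve. The quantity $\norm{R}_\square^4$ is the average of a function on $\Gamma^4$ whose $A$-norm is at most $K^{O(1)}\eta^{-12}$. As $\eta^{-12}q^{-1/2}=q^{-1/10}$, Lemma \ref{lem:weil} shows that averaging over $\gamma(V)^4$ instead changes it negligibly. On restricting to $X_\ell\times X_{\ell''}$, we deduce that the kernel
\[
R'(x,y):=R(\gamma(x),\gamma(y))/\omega_\ell(\gamma(x))
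\]
satisfies $\norm{R'}_\square\ll\eps^{1/2}$ with respect to $P_\ell\times P_{\ell''}$. Here the density $\omega_\ell^2$ of $P_\ell$ cancels the denominators.

Put $E:=W-ab$. Comparing Fourier coefficients, and using the bounds $\norm{\rho}_A,\norm{\nu_{\ell''}}_A\leq K$, we see that $\norm{g^*-G''}_\infty$ and $\norm{h^*-H''}_\infty$ are negligible. Lemma \ref{lem:transfer}, applied with $B=K^{O(1)}$, therefore shows that $\norm{E-R'}_{\cut}$ is negligible. Since $|E|\leq K^{O(1)}$, replacing one of the four factors in the integral defining $\norm{E}_\square^4$ by $R'$ changes it negligibly. Thus
\[
\norm{E}_\square^4\leq\norm{R'}_\square\norm{E}_\square^3+(\text{negligible}),
\]
which proves (i).

(ii) Let $g^+:=\sqrt{\mu_\ell\circ\kappa}\,\nu_\ell$ and $h^+:=(\mu_{\ell'}\circ\kappa)\sqrt{\nu_\ell}$, so that $g_\ell\leq g^+$ and $h_{\ell'}\leq h^+$. We apply Lemma \ref{lem:transfer} to these functions, with the models $\sqrt{\mu_\ell}\,\nu_\ell$ and $\mu_{\ell'}\sqrt{\nu_\ell}$. The resulting function \eqref{eq:Phi} is
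\[
\Phi^+(u,v)=\sqrt{\nu_\ell(v)}\ \E_{u'}\mu_{\ell'}(u')\sqrt{\mu_\ell(u/\sigma(u'))}\leq e^{\eps}\omega_\ell(u,v).
\]
If $y\in X_{\ell''}$, then $N_\ell(\kappa(y))+M_\ell(y)\leq4\eps$, and so $\Phi^+(\gamma(x)\gamma(y))\leq2\omega_\ell(\gamma(x))$. We may therefore take
\[
W^+(x,y):=11+\frac{g^+(x+y)h^+(xy)-\Phi^+(\gamma(x)\gamma(y))}{\omega_\ell(\gamma(x))}.\qedhere
\]
\end{proof}

We turn to lower bounds for $a$ and $b$. These use positive definiteness and make no use of regularity.

\begin{proposition}[Relative expansion]\label{prop:expand}
\leavevmode
\begin{enumerate}[(i)]
\item For every admissible triple and $t>0$, we have $P_\ell\{x\in A\cap X_\ell:a(x)<t\}\leq4t$.
\item Let $I$ be a block and let $\ell''$ lie in a later block. For $\ell\in I$, put
\[
Y_\ell:=\Big\{x\in A\cap X_\ell:\sum_{\ell'\in I,\ \ell'>\ell}b_{\ell',\ell''}(x)<1\Big\}.
\]
Then $\sum_{\ell\in I}P_\ell(Y_\ell)\leq20$.
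\end{enumerate}
\end{proposition}

\begin{proof}
(i) Call the set $Y$, and put $f:=1_Yg_\ell$. Since $0\leq f\leq g_\ell$,
\[
\sum_{\xi\in\hat U}\hat\rho(\xi)|\tilde f(\xi,1)|^2=\E_{x,z}f(x)f(z)\rho(\kappa(x)/\kappa(z))\leq\int_Ya\,dP_\ell\leq tP_\ell(Y).
\]
On the other hand, \eqref{eq:smooth} and Cauchy--Schwarz give
\[
\tfrac12P_\ell(Y)\leq\E_xf(x)(\sqrt{\mu_\ell}*\rho)(\kappa(x))\leq\Big(\sum_\xi\hat\rho(\xi)|\tilde f(\xi,1)|^2\Big)^{1/2},
\]
where we have used $0\leq\hat\rho\leq1$ and $\norm{\sqrt{\mu_\ell}}_2=1$. Comparing the two estimates proves (i).

(ii) Let $\nu$ be the weight on $V$ for the block $I$. The bilinear form $[f,f']:=\E_xf(x)(f'*\nu_{\ell''})(x)$ is symmetric and positive semidefinite, and $[\sqrt\nu,\sqrt\nu]\leq1$. Put
\[
f_\ell:=1_{Y_\ell}h_\ell,\qquad f:=\sum_{\ell\in I}f_\ell,\qquad \Sigma:=\sum_{\ell\in I}P_\ell(Y_\ell).
\]
For $\ell,\ell'\in I$ we have $[f_\ell,f_{\ell'}]\leq\int_{Y_\ell}b_{\ell',\ell''}\,dP_\ell$. We bound the terms with $\ell'>\ell$ using the definition of $Y_\ell$, those with $\ell'<\ell$ by symmetry, and the diagonal using \eqref{eq:ab}. This gives $[f,f]\leq2\Sigma+3\Sigma$. By \eqref{eq:smooth}, $[f,\sqrt\nu]\geq\Sigma/2$. Cauchy--Schwarz now yields $\Sigma^2/4\leq5\Sigma$.
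\end{proof}

\section{Counting cliques and the proof of the main theorem}\label{sec:proof}

The kernels $W$ can be exponentially large, so we need a counting lemma whose error term depends only on the mean of their majorants.

\begin{lemma}[Counting relative to a pseudorandom majorant]\label{lem:count}
There is an absolute constant $C_2$ with the following property. Let $(X_i,P_i)$, $1\leq i\leq k$, be finite sets with measures of total mass at most $2$, and let $0<\delta\leq1\leq B$. For $i<j$, let $W_{ij},W'_{ij},W^+_{ij}$ be kernels on $X_i\times X_j$ and let $c_{ij}\in[0,11]$. Suppose that
\[
|W_{ij}|,|W'_{ij}|\leq W^+_{ij}\leq B,\qquad\norm{W_{ij}-W'_{ij}}_\square\leq\delta,\qquad\norm{W^+_{ij}-c_{ij}}_{\cut}\leq\delta^4(2B)^{-C_2k^2}.
\]
Then for any functions $f_i:X_i\to[-1,1]$,
\[
\Big|\int\prod_if_i(x_i)\Big(\prod_{i<j}W_{ij}(x_i,x_j)-\prod_{i<j}W'_{ij}(x_i,x_j)\Big)\Big|\leq2^{O(k^2)}\delta.
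\]
\end{lemma}

\begin{proof}
We change one kernel at a time. Suppose that we are changing the kernel indexed by $(i,j)$. Write $E:=W_{ij}-W'_{ij}$, $x:=x_i$ and $y:=x_j$, and let $z$ be the tuple of remaining variables. We must bound
\[
J:=\int E(x,y)\alpha_0(z)\alpha_1(x,z)\alpha_2(y,z),
\]
where each $|\alpha_s|$ is at most the product $\beta_s$ of the corresponding majorants $W^+$. Apply Cauchy--Schwarz first in $(x,z)$ with weight $\beta_0\beta_1$, and then in $(y,y',z)$ with weight $\beta_0(z)\beta_2(y,z)\beta_2(y',z)$. This gives $J^4\leq J_1^2J_2J_3$, where
\begin{align*}
J_1&:=\int\beta_0(z)\beta_1(x,z),\qquad J_2:=\int\beta_0(z)\beta_2(y,z)\beta_2(y',z),\\
J_3&:=\int\beta_0(z)\beta_1(x,z)\beta_1(x',z)\beta_2(y,z)\beta_2(y',z)\\
&\hspace{8em}\times E(x,y)E(x,y')E(x',y)E(x',y').
\end{align*}
Each of these integrals involves $O(k^2)$ kernels, and no two of them depend on the same pair of variables. We may therefore use the bound on the cut norm to replace the majorants by their constants, one at a time. If $C_2$ is large, the total error is at most $\delta^4$. Hence $J_1,J_2\leq2^{O(k^2)}$ and $J_3\leq2^{O(k^2)}\delta^4$.
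\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Construct the levels as in Proposition \ref{prop:levels}. By \eqref{eq:mass}, each block $I$ has a colour class $A$ with
\begin{equation}\label{eq:popular}
\E_{\ell\in I}P_\ell(A\cap X_\ell)\geq(1-1/m)/r.
\end{equation}
There are $kr$ blocks, so one class $A$ satisfies \eqref{eq:popular} for $k$ of them, say $I_1<\dots<I_k$.

We choose levels $\ell_i\in I_i$ and sets $A_i\subset A\cap X_{\ell_i}$ in the order $i=k,k-1,\dots,1$. Suppose that $\ell_j$ has been chosen for all $j>i$. For each $\ell\in I_i$ and each $j>i$, delete from $A\cap X_\ell$ the following sets:
\begin{itemize}
\item the set $Y_\ell$ of Proposition \ref{prop:expand}(ii), with $\ell''=\ell_j$;
\item for each $\ell'\in I_i$ with $\ell'>\ell$, the set on which $a_{\ell,\ell',\ell_j}<m^{-2}$.
\end{itemize}
By Proposition \ref{prop:expand}, the $P_\ell$-measure deleted is at most $24k/m$ on average over $\ell\in I_i$. We may assume that $m\geq50kr$. Then \eqref{eq:popular} shows that for some $\ell_i\in I_i$, the remaining set $A_i$ has
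\[
P_{\ell_i}(A_i)\geq\frac1{2r}\geq\frac1m.
\]

For $i<j$, define kernels on $X_{\ell_i}\times X_{\ell_j}$ by
\[
W_{ij}(x,y):=\frac1m\sum_{\ell'}W_{\ell_i,\ell',\ell_j}(x,y),\qquad W'_{ij}(x,y):=\frac1m\sum_{\ell'}a_{\ell_i,\ell',\ell_j}(x)b_{\ell',\ell_j}(x),
\]
where $\ell'$ runs over the levels of $I_i$ which exceed $\ell_i$. By construction, $W'_{ij}(x,y)\geq m^{-3}$ whenever $x\in A_i$. Therefore, integrating with respect to $P_{\ell_1}\times\dots\times P_{\ell_k}$,
\[
\int\prod_i1_{A_i}(x_i)\prod_{i<j}W'_{ij}(x_i,x_j)\geq m^{-k-3\binom k2}\geq m^{-2k^2}.
\]

Form $W^+_{ij}$ from the majorants of Proposition \ref{prop:uniform}(ii), by summing over the same $\ell'$ and dividing by $m$. By \eqref{eq:ab}, it dominates both $W_{ij}$ and $W'_{ij}$. If $C_1$ is large, then Proposition \ref{prop:uniform} shows that Lemma \ref{lem:count} applies with $B=K^{O(1)}$ and $\delta=O(\eps^{1/2})=O(m^{-3k^2})$. Since $C_0$ is large, we deduce that
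\[
\int\prod_i1_{A_i}(x_i)\prod_{i<j}W_{ij}(x_i,x_j)\geq m^{-2k^2}-2^{O(k^2)}m^{-3k^2}\geq\tfrac12m^{-2k^2}.
\]

The integrand is at most $K^{O(k^2)}$, and it vanishes unless all of the elements \eqref{eq:clique} lie in $A$. Each $P_{\ell_i}$ has density at most $K^2$. Hence there are at least $K^{-O(k^2)}q^k$ tuples for which all of these elements lie in $A$. The expressions \eqref{eq:clique} are distinct polynomials of degree at most two, so two of them coincide for only $O(k^4q^{k-1})$ tuples. When $C_1$ is large, discarding these leaves at least half of our tuples. Since $\log K=(C_0kr)^{90k^2}$, the theorem follows.
\end{proof}

\end{document}
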